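# Bloch's formula for zero-cycles on singular varieties and for zero-cycles with modulus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Levine–Weibel Chow group of zero-cycles of a reduced quasi-projective scheme of pure dimension $d$ over any field is $H^d(X,\mathcal K^M_d)$, in both the Zariski and the Nisnevich topology. We prove the corresponding formula for the Kerz–Saito Chow group with modulus of any regular quasi-projective scheme. Both Chow groups are then identified with Elmanto–Morrow motivic cohomology groups. The results are integral and hold in every dimension and characteristic.

## 1. Introduction

For a smooth variety of dimension $d$, Bloch's formula in Kato's form says that $CH_0(X)\cong H^d(X,\mathcal K^M_d)$. There are two standard extensions of the left side: the Levine–Weibel group $CH_0^{LW}(X,Y)$ of a singular variety [LW], and the Kerz–Saito group with modulus $CH_0(X|D)$ [KeS]. Whether these groups have the expected cohomological descriptions is a basic question of the subject. It lies behind the study of their torsion and their cycle class maps, as in [B]. We answer it for both groups.

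Throughout, $k$ is an arbitrary field and $d\ge1$.

**Theorem A.** *Let $X$ be a reduced quasi-projective $k$-scheme of pure dimension $d$, and let $Y$ be a nowhere dense closed subset containing the singular locus. The cycle class induces isomorphisms*
$$CH_0^{LW}(X,Y)\cong H^d_{\rm Zar}(X,\mathcal K^M_d)\cong H^d_{\rm Nis}(X,\mathcal K^M_d).$$

Put $\mathcal K^M_{m,(X,D)}=\ker(\mathcal K^M_{m,X}\to\mathcal K^M_{m,D})$.

**Theorem B.** *Let $X$ be a regular quasi-projective $k$-scheme of pure dimension $d$, and let $D$ be a nowhere dense closed subscheme, for example any effective Cartier divisor. The cycle class induces isomorphisms*
$$CH_0(X|D)\cong H^d_{\rm Zar}(X,\mathcal K^M_{d,(X,D)})\cong H^d_{\rm Nis}(X,\mathcal K^M_{d,(X,D)}).$$

**Theorem C.** *In the situations of Theorems A and B respectively,*
$$CH_0^{LW}(X,Y)\cong H^{2d}_{\rm mot}(X,\mathbb Z(d)),\qquad CH_0(X|D)\cong H^{2d}_{\rm mot}(X,D;\mathbb Z(d)),$$
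*where the right sides are the absolute and relative motivic cohomology of* [EM].

### Previous results

Theorem A was known in the following cases.

- Curves [LW].
- Surfaces, by Levine [L1] and Binda–Krishna–Saito [BKS]; see also [GKR]. Over finite fields these results use the lci variant of the Chow group.
- Over an algebraically closed field and for the Nisnevich topology, affine schemes and projective schemes regular in codimension one (Gupta–Krishna [GK1]).
- A class of normal projective varieties over finite fields (Ghosh–Krishna [GhK]).

Gupta and Krishna also constructed the map to Nisnevich cohomology over infinite perfect fields and proved it surjective. They state the general formula as an open question [GK1, §1.1]. Levine recently proved that, over an infinite field, the kernel of the cycle map to $K_0(X)$ is killed by $(d-1)!$ [L2]. Milnor K-theory is necessary in Theorem A: with Quillen K-sheaves the formula fails in dimension three, by an example of Levine and Srinivas (see [GK1, §1.1]).

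Theorem B was known for surfaces [BK, BKS, GKR]. In higher dimension it was known for projective varieties over finite fields, by class field theory [GK2]. Over algebraically closed fields it was known when $X$ is affine, or when $X$ is projective and $D$ is integral [GK1]. Theorem B answers Question V of Kerz and Saito (see [GK1, §1.6]), without passing to a limit over $D$.

The first part of Theorem C was known for surfaces over infinite fields [EM, Theorem 1.11]. Levine [L2] reports an unpublished comparison by Elmanto and Morrow of motivic and Milnor K-cohomology over perfect fields. We do not use it. Section 9 proves the comparison we need, together with its relative form.

We also show that $CH_0^{LW}(X,Y)$ is independent of $Y$ and equals the lci Chow group of [BK]. This gives the moving lemma expected in [GKR, §1.5].

### Method and credit

We construct an inverse to the cycle map. Its construction is by induction on dimension, through punctured local spectra and cycles with Milnor K-theory coefficients. The main new step is Proposition 5.1. It shows that local symbols with values in the Chow group itself satisfy a Parshin-type reciprocity law around every singular point.

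Several ingredients have earlier sources. Local symbols on curves go back to Rosenlicht and Serre. The study of top cohomology by local cohomology, and its generation by regular points, are due to Kato and Saito [KaS]; see also [GK1]. Lemma 3.3(a) uses the Bass–Tate method as adapted to local rings by Kerz, and Lemma 3.3(b) is due to Kato. The double is due to Binda and Krishna [BK]. Section 9 uses the blow-up method of Kerz–Strunk–Tamme, as does [EM].

## 2. Cycles with coefficients

Write $K_m(F)$ for the Milnor K-group of a field, and $K_m(x)=K_m(k(x))$. Residues are normalized by $\partial\{\pi,u_2,\dots,u_m\}=\{\bar u_2,\dots,\bar u_m\}$.

We use the standard properties of residues and norms [Ka, R]. The Gersten complex of an excellent scheme is a complex, compatible with proper push-forward and étale pull-back. The projection formula and Weil reciprocity hold.

Let $O$ be an excellent one-dimensional Cohen–Macaulay local ring with closed point $c$ and generic points $\eta$. For a nonzerodivisor $h$ and units $u_i$, the projection formula and [F, Appendix A] give
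$$\sum_\eta \ell(O_\eta)\,\partial_c\{h,u_1,\dots,u_r\}_\eta=\ell(O/h)\,\{u_1(c),\dots,u_r(c)\}.\tag{1}$$

### Pairs

A *pair* $(X,Y)$ of dimension $e$ consists of:

- a Jacobson scheme $X$, quasi-projective over an excellent ring containing a field, in which all maximal chains of irreducible closed subsets have length $e$;
- a closed subset $Y$ such that $U=X\setminus Y$ is regular and dense.

We fix an embedding of $X$ in a projective space over that ring. A *form* is a homogeneous polynomial. We write $X_{(i)}$ for the set of points whose closure has dimension $i$.

Finite subsets of $X$ lie in affine opens, so they have semilocal rings, where we use the Chinese remainder theorem freely. To make a function a unit at a nonclosed point, we make it a unit at a closed specialization. Since $X$ is Jacobson, this specialization can be chosen outside any closed set not containing the point.

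Cohomology is either Zariski or Nisnevich. Accordingly, $\mathcal O_y$ denotes $\mathcal O_{X,y}$ or its henselization.

If $y$ has codimension $q\ge1$, let $X_y^\circ$ be the punctured spectrum of $\mathcal O_y$. With the preimage of $Y$, it is a pair of dimension $q-1$. Indeed, punctured noetherian local schemes are Jacobson, and the henselization of an excellent equidimensional local ring is excellent and equidimensional. Forms on $X_y^\circ$ are taken to be elements of $\mathcal O_y$. All residue fields of $X_y^\circ$ are infinite, since a finite domain is a field.

Also, $(\mathbb P^1_X,\mathbb P^1_Y)$ is a pair of dimension $e+1$. We omit the closed subset from the notation when it is the preimage of $Y$.

### The groups $A_n$

For $n\ge0$ put $Z_n(U)=\bigoplus_{x\in U_{(0)}}K_n(x)$, and let
$$\partial^U:\bigoplus_{c\in U_{(1)}}K_{n+1}(c)\to Z_n(U)$$
be the Gersten differential of $U$.

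A *parameter curve* is a closed subscheme $C\subset X$ of pure dimension one such that $C\cap Y$ is finite and the ideal of $C$ is generated by $e-1$ elements at each point of $C\cap Y$. It need not be reduced.

Let $\Lambda_C$ be the semilocal ring of $C$ at $C\cap Y$ and at its generic points. For $u_0,\dots,u_n\in\Lambda_C^\times$ put
$$\{u\}_C=\big(\ell(\mathcal O_{C,c})\,\{u_0(c),\dots,u_n(c)\}\big)_c,$$
where $c$ runs over the generic points of $C$. We use the same notation for germs of curves. Let $R_n(X,Y)$ be generated by all the elements $\partial^U\{u\}_C$, and set
$$A_n(X,Y)=Z_n(U)/R_n(X,Y).$$

**Theorem 2.1.** *Let $(X,Y)$ be a pair of dimension $e$, and assume*

**(H)** *$n=0$, or all residue fields of $X$ are infinite.*

*Then the cycle class induces $A_n(X,Y)\cong H^e(X,\mathcal K^M_{n+e})$ in both topologies.*

The proof occupies §§3–7.

Say that forms $s_1,\dots,s_j$ are *in general position* if, for every subset $I$ of the indices,
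$$\dim V(s_I)\le e-|I|,\qquad \dim (V(s_I)\cap Y)\le e-1-|I|.$$
Negative dimension means empty.

**Lemma 2.2.** *Let $Z\subset X$ be a closed subscheme with $\dim Z\le r\le e$ and $\dim(Z\cap Y)\le r-1$. For finitely many closed points $z\in Z$, let $V_z$ be a quotient of $\mathcal I_Z\otimes k(z)$ of dimension $e-r$. Then there are forms $s_1,\dots,s_{e-r}$ in general position which vanish on $Z$ and give a basis of every $V_z$.*

*Proof.* Suppose $s_1,\dots,s_{i-1}$ have been chosen. For $I\subset\{1,\dots,i-1\}$, the form $s_i$ must not vanish on any component of $V(s_I)$ or $V(s_I)\cap Y$ of the largest permitted dimension. These dimensions are at least $r+1$ and $r$ respectively, so no such component lies in $Z$. Choose a closed point outside $Z$ on each.

At each of these points, and at each of the given points, $s_i$ must avoid a proper subspace of the fibre of $\mathcal I_Z$. For each point choose a form vanishing on $Z$ that does so. Multiply it by a form which is nonzero at that point and zero at the others. Equalize the degrees and add. ∎

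If $\mathcal I_Z$ is generated by $e-r$ elements at $z$, we may take $V_z=\mathcal I_Z\otimes k(z)$. Then $V(s)=Z$ near $z$. This has three consequences.

**(G1)** A germ of dimension $r$ at a closed point, cut out by $e-r$ equations and with no component in $Y$, extends to a subscheme $V(s_1,\dots,s_{e-r})$ in general position.

**(G2)** Every $c\in U_{(1)}$ is a generic point of multiplicity one of a curve $V(s_1,\dots,s_{e-1})$ in general position. For this, use a regular closed point of $\overline{\{c\}}\cap U$.

**(G3)** The curves $V(s_1,\dots,s_{e-1})$ in general position suffice to generate $R_n(X,Y)$.

To see (G3), treat the components of $C$ that miss $Y$ by (G2). For the remaining components, apply the lemma at the points of $C\cap Y$. In both cases extend the functions by $1$ on the added components.

## 3. Symbols in dimension one

Let $m\ge1$, and let $S$ be a finite nonempty set of normalized discrete valuations of a field $F$. Let $\Phi^N_S\subset K_m(F)$ be generated by the symbols $\{1+a,f_2,\dots,f_m\}$ with $v(a)\ge N$ for all $v\in S$. A homomorphism out of $K_m(F)$ is *$S$-continuous* if it kills some $\Phi^N_S$.

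**Lemma 3.1.** *For $N\ge1$ we have $K_m(F)/\Phi^N_S\cong\bigoplus_{v\in S}K_m(F)/\Phi^N_v$. The summand at $v$ is unchanged if $F$ is replaced by its henselization at $v$.*

*Proof.* For $m=1$ this is weak approximation. Write $G_v=F^\times/\Phi^N_v$. The graded ring $K_*(F)/\Phi^N_S$ is the tensor algebra on $\bigoplus G_v$ modulo the Steinberg relations.

Fix $v$. Take nonzero $a$ with $v(a)\ge N$, and nonzero $b_w$ with $w(b_w)\ge N$ for $w\ne v$. Choose $t$ close to $a$ at $v$ and to $1-b_w$ at each $w\neq v$. The relation $\{t,1-t\}=0$ says that the product of $a\in G_v$ with $(b_w)\in\bigoplus_{w\neq v}G_w$ vanishes. Such elements generate these two groups. Hence $G_v\cdot G_w=0$ for $v\ne w$.

Each Steinberg relation is now the sum of its components at the various $v$. Each component is itself a relation: approximate $t$ at $v$ by an element that is close to $0$ at the other valuations. This proves the decomposition. The last assertion follows because $F$ is dense in its henselization. ∎

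**Lemma 3.2.** *Let $O$ be a reduced excellent semilocal ring whose maximal ideals have height one. Let $J$ be an ideal whose radical is the Jacobson radical. Let $F$ be the function field of a component, and $S$ its set of valuations over the closed points.*

*For $N\gg0$, the group $\Phi^N_S$ lies in the subgroup generated by symbols of elements of $1+J$ that equal $1$ on all other components.*

*Proof.* The Steinberg relation for $(1-a)/(1-ab)$ gives
$$\{1-ab,\,a\}=\Big\{\frac{1-a}{1-ab},\frac{1-b}{1-ab}\Big\}.$$
Suppose $v(z)\ge3N_0$ and $N_0\le v(a)\le2N_0$ for all $v\in S$. Taking $b=z/a$, we write $\{1-z,a\}$ as a symbol whose two entries are $\equiv1$ to order $N_0$ on $S$. Such elements $a$ generate $F^\times$.

By iteration, $\Phi_S^{3^{m-1}N_0}$ lies in the group generated by symbols all of whose entries are $\equiv1$ to order $N_0$. The normalization of $O$ is finite. So for $N_0\gg0$ these entries, extended by $1$, lie in $1+J$. ∎

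**Lemma 3.3.** *Let $O$ be a local ring. Assume that its residue field is infinite or that $m=1$.*

(a) *Let $O\to F_i$ be finitely many maps to fields. Let $P\in O[T]$ be monic, and let $u_1,\dots,u_m\in(O[T]/P)^\times$. Then*
$$\Big(\sum_{z\in V(P)_{F_i}}\operatorname{ord}_z(P)\,N_{k(z)/F_i}\{u_1(z),\dots,u_m(z)\}\Big)_i\in\bigoplus_iK_m(F_i)$$
*is a sum of symbols of units of $O$.*

(b) *Suppose $O$ is an excellent discrete valuation ring, with valuation $v$ and fraction field $F$. Let $F'/F$ be finite, and let $S'$ be the set of valuations over $v$. For every $N$ there is an $N'$ with $N_{F'/F}(\Phi^{N'}_{S'})\subset\Phi^N_v$.*

*Proof.* (a) For $m=1$, use the determinant. Otherwise we induct on $r=\deg P$, the case $r=0$ being empty.

Write successively $u_j=a_j/b_j$ modulo $P$. We require that $a_j,b_j$ have degree $r-1$ and unit leading coefficients, and that they be comaximal with $P$ and with the $a_i,b_i$ for $i<j$. Over the residue field, multiplication by $u_j$ is a linear automorphism of the polynomials modulo $P$. So these are nonempty Zariski open conditions on the reduction of $b_j$, and they can be met.

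By multilinearity we may thus assume that $P,u_1,\dots,u_m$ are pairwise comaximal polynomials with unit leading coefficients, and $\deg u_j<r$. Apply Weil reciprocity to $\{P,u_1,\dots,u_m\}$ over each $F_i$. The zeros of $P$ contribute the element in question. The zeros of each $u_j$ are handled by induction. The residue at infinity is a sum of symbols in $-1$ and the leading coefficients, given by a formula independent of $i$.

(b) By transitivity of norms and Lemma 3.1, we may assume $F'=F(\theta)$, where $\theta$ has minimal polynomial $P\in O[T]$. Let $\pi$ be a uniformizer. By Lemma 3.2 it suffices to treat $\xi=\{u_1,\dots,u_m\}$ with all $u_j\in1+\pi^NO[\theta]$.

Apply (a) to the local ring $\widetilde O=O\times_{O/\pi^N}O$, its two maps to $F$, and the units $(u_j,1)$. It shows that $(N_{F'/F}\xi,0)$ is a sum of symbols of units of $\widetilde O$. The two components of any such symbol agree modulo $\Phi^N_v$. ∎

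## 4. The cycle map

This section does not use (H).

Let $\mathcal K_m$ be the improved Milnor K-sheaf. By [Ke, Proposition 10 and Theorem 13], the map $\mathcal K^M_m\to\mathcal K_m$ is surjective, and is bijective on fields and on local rings with infinite residue field. Moreover, $\mathcal K_m$ has a Gersten resolution on regular schemes containing a field. The kernel of the map has zero stalks at nonclosed points, so the two sheaves have the same cohomology in positive degrees. We work with $\mathcal K_m$.

Consider the Cousin complex
$$E^q=\bigoplus_{\operatorname{codim}y=q}H^q_y,\qquad H^q_y=H^q_y(\operatorname{Spec}\mathcal O_y,\mathcal K_m),$$
with differential $\mathsf d$. Cohomological dimension is bounded by dimension, so local cohomology at $y$ vanishes in degrees above $\operatorname{codim}y$. The coniveau spectral sequence therefore gives
$$H^e(X,\mathcal K_m)=\operatorname{coker}(\mathsf d:E^{e-1}\to E^e).\tag{2}$$
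The boundary map
$$H^{q-1}(X_y^\circ,\mathcal K_m)\to H^q_y\tag{3}$$
is surjective for $q=1$ and bijective for $q\ge2$. The component $\mathsf d_y:E^{q-1}\to H^q_y$ is restriction to $X_y^\circ$, followed by (2) for $X_y^\circ$ and then (3).

Write $E^q=E^q_U\oplus E^q_Y$. The Gersten resolution identifies the quotient complex $E_U^\bullet$ with the Gersten complex of $U$. For $m=n+e$ we obtain the cycle map
$$\rho:Z_n(U)=E^e_U\to H^e(X,\mathcal K_{n+e}).$$

Suppose $y$ has codimension one in the closure of $s$. In the Nisnevich case, the points of $X_y^\circ$ above $s$ correspond to the valuations of $k(s)$ over $y$. Their residue fields are the corresponding henselizations of $k(s)$.

**Lemma 4.1.** *Let $y$ have codimension $q$, with $1\le q\le m$.*

(a) *Let $C=V(h_1,\dots,h_{q-1})\subset\operatorname{Spec}\mathcal O_y$ have dimension one and no component over $Y$. For $u_0,\dots,u_{m-q}\in\mathcal O_y^\times$, we have $\mathsf d_y\{u\}_C=0$.*

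(b) *For a closed point $s$ of $X_y^\circ$ over $U$, the map $\mathsf d_y:K_{m-q+1}(s)\to H^q_y$ is continuous for the valuations over $y$.*

*Proof.* (a) Start with $1\in H^0(\mathcal K_0)$. Given a class in $H^{i-1}_{V(h_1,\dots,h_{i-1})}(\mathcal K_{i-1})$, restrict it to the locus $h_i\ne0$, multiply by $\{h_i\}$, and take the boundary in $H^i_{V(h_1,\dots,h_i)}(\mathcal K_i)$. After $q-1$ steps, multiply by $\{u_0,\dots,u_{m-q}\}$. We obtain a class in $H^{q-1}_C(\operatorname{Spec}\mathcal O_y,\mathcal K_m)$.

At a generic point of $C$ the ambient ring is regular and the $h_i$ form a regular sequence. By the Gersten resolution and (1), the class restricts to $\pm\{u\}_C$ on $X^\circ_y$. Since it extends over $y$, its boundary vanishes.

(b) Lemma 2.2 for $X_y^\circ$, with $r=0$, gives a germ $C$ as in (a) containing $s$ with multiplicity one. Apply (a) and Lemma 3.2 for $C_{\rm red}$. ∎

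**Lemma 4.2.** *For $1\le q\le\min(m,e)$, we have $E^q=E^q_U+\mathsf dE^{q-1}_U$.*

*Proof.* We induct on $q$, for all pairs. Let $y\in Y$ have codimension $q$. By (3) and induction, $H^q_y$ is generated by elements $\mathsf d_y\alpha'$ with $\alpha'\in K_{m-q+1}(s')$, where $s'$ is a closed point of $X_y^\circ$ above some $s\in U$. For $q=1$ this holds because $U$ is dense.

The closure of $s$ contains only finitely many points of $Y$ of codimension $q$. By Lemma 3.1, choose $\alpha\in K_{m-q+1}(s)$ close to $\alpha'$ at the valuations belonging to $s'$, and close to $0$ at all other valuations over these points. By Lemma 4.1(b), the component of $\mathsf d\alpha$ in $E^q_Y$ is $\mathsf d_y\alpha'$. ∎

**Proposition 4.3.** *The map $\rho$ induces a surjection $A_n(X,Y)\to H^e(X,\mathcal K_{n+e})$. It is bijective if $e\le1$.*

*Proof.* The case $e=0$ is trivial. For $e\geq 1$, Lemma 4.1(a) gives $\mathsf d\{u\}_C=\partial^U\{u\}_C$, so $\rho$ kills the relations. Lemma 4.2 gives surjectivity.

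Let $e=1$. Then $X$ is itself a parameter curve. It suffices to show that the kernel of $E^0\to E^1_Y$ is generated by symbols of units of $\Lambda_X$. Components missing $Y$ impose no condition and may be ignored.

For $x\in Y$, put $G_x=\bigoplus_{v|x}K_{n+1}(\eta_v)/\Phi^N_v$, where $\eta_v$ is the generic point carrying $v$. By Lemma 3.1, $E^0\to\bigoplus_xG_x$ is onto. For $N\gg0$, Lemma 3.2 shows two things. Its kernel consists of sums of symbols of units of $\Lambda_X$. Also, $H^1_x=G_x/G'_x$, where $G'_x$ is generated by symbols of units of $\mathcal O_x$. By the Chinese remainder theorem, the symbols of units of $\Lambda_X$ generate $\bigoplus_xG'_x$. ∎

## 5. Reciprocity around a singular point

In §§5–6 assume (H) and $e\ge1$, and write $A=A_n(X,Y)$.

Let $c\in U_{(1)}$, and let $S$ be the finite set of valuations of $k(c)$ over points of $Y$. If $S$ is empty, $\partial^U:K_{n+1}(c)\to A$ is zero. Otherwise it is $S$-continuous, by (G2) and Lemma 3.2. Lemma 3.1 then gives a unique decomposition
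$$-\partial^U=\sum_{v\in S}\lambda_v,$$
where each $\lambda_v:K_{n+1}(c)\to A$ is $v$-continuous.

For a closed point $x\in X$ define
$$\lambda_x:\bigoplus_{c\in U_{(1)}}K_{n+1}(c)\to A$$
as follows. For $x\in Y$, it is the sum of the $\lambda_v$ with $v$ over $x$. For $x\in U$, it is the residue at $x$ followed by $K_n(x)\to A$. By construction,
$$\sum_{x\in X_{(0)}}\lambda_x=0.\tag{4}$$

Let $C$ be a curve germ at $x\in Y$, cut out by $e-1$ equations and with no component in $Y$. For units $u_0,\dots,u_n$ at $x$, we have
$$\lambda_x\{u\}_C=0.\tag{5}$$
Indeed, extend $C$ by (G1). Choose units $u_i'\in\Lambda_C^\times$ close to $u_i$ at $x$ and close to $1$ at the other points of $C\cap Y$. By continuity, $\lambda_x\{u\}_C=-\partial^U\{u'\}_C$, which is zero in $A$.

For a surface or surface germ $W$ with generic points $\eta\in U$, and $\xi\in\bigoplus_\eta K_{n+2}(\eta)$, put
$$\partial_W\xi=\Big(\sum_\eta\ell(\mathcal O_{W,\eta})\,\partial_c\xi_\eta\Big)_{c\in U_{(1)}}.$$

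**Proposition 5.1.** *Let $e\ge2$, let $x\in Y$ be closed, and put $m=n+2$. Let $W\subset\operatorname{Spec}\mathcal O_{X,x}$ be a surface germ cut out by $e-2$ equations, with no component in $Y$. Suppose that $f_1,\dots,f_m\in\mathcal O_{X,x}$ vanish on no component of $W$ and on no curve of $W\cap Y$. Then*
$$\lambda_x\big(\partial_W\{f_1,\dots,f_m\}\big)=0.$$

*Proof.* Extend $W$ by (G1). Then $W\cap U$ is Cohen–Macaulay and $\dim(W\cap Y)\le1$.

Let $V\subset W_{\rm red}$ be the complement of the closure of the non-normal locus of $W_{\rm red}\cap U$. The set $\Sigma_0=(W\cap Y)\setminus V$ is finite. Let $\widetilde W$ be the normalization of $W_{\rm red}$ in $V$. It is finite over $W$, isomorphic to $W_{\rm red}$ over $V$, and normal over $U$.

For a closed point $z\in W$, let $R_z$ be the semilocal ring of $\widetilde W$ over $z$, with Jacobson radical $\mathfrak r_z$. A *unit at $z$* means a unit of $R_z$. Call a rational function on $W_{\rm red}$ *admissible* if it is a unit at the generic points of $W$ and at the one-dimensional points of $W\cap Y$.

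Put $\sigma_z=\lambda_z\circ\partial_W$. It has three properties.

**(i)** $\sum_{z\in W\cap Y}\sigma_z=0$.

This follows from (4), since $\sigma_z=0$ for $z\in U$ by the Gersten complex.

**(ii)** Let $z\in (W\cap Y)\setminus\Sigma_0$. If $g_1,\dots,g_m$ are admissible and at most one of them is a non-unit at $z$, then $\sigma_z\{g_1,\dots,g_m\}=0$.

Indeed, write the exceptional entry as a quotient of elements of $\mathcal O_{X,z}$ vanishing on no component of $W$ and no curve of $W\cap Y$. Then apply (1) and (5).

**(iii)** Given $z\in W\cap Y$ and generically invertible rational functions $g_1,\dots,g_m$, there is an $N$ such that
$$\sigma_z\{w_1g_1,\dots,w_mg_m\}=\sigma_z\{g_1,\dots,g_m\}\quad\text{for all } w_i\in1+\mathfrak r_z^N.$$

Indeed, the difference of the two symbols is a sum of symbols having some $w_i$ as an entry. Compute their residues on $\widetilde W$, along curves that meet the fibre over $z$ and do not lie over $Y$. Only the finitely many curves in the divisors of the $g_j$ contribute. Along these, each residue is a multiple of $\{\bar w_i\}$. The claim follows from Lemma 3.3(b) and the continuity of the $\lambda_v$.

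Now put $R=R_x$ and $\mathfrak r=\mathfrak r_x$. Let $\mathcal P$ consist of the minimal primes of $R$ and its height-one primes over $Y$. Let $M$ be the set of elements of $R$ lying in no prime of $\mathcal P$, and let $G$ be its group of fractions.

For $f\in G$, let $|f|$ be the finite set of height-one primes of $R$ at which $f$ is not a unit. The local rings at these primes are discrete valuation rings. Let $\|f\|$ be the set of points of $Y\setminus\{x\}$ that lie on the images in $W$ of the closures of the curves in $|f|$. This set is finite.

Fix $f_3,\dots,f_m\in M$ and put
$$\langle f,g\rangle=\sigma_x\{f,g,f_3,\dots,f_m\}.$$
We show in three steps that this pairing vanishes on $G\times G$. We will use the identity
$$\{f,g\}=\{-f/g,\ f+g\},\tag{6}$$
which is the Steinberg relation for $f/(f+g)$.

**Step 1: $\langle f_1,f_2\rangle=0$ if $f_1,f_2\in M$ and $\|f_1\|\cap\|f_2\|=\emptyset$.**

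We first globalize the functions. Let $f\in M$, and let $T$ be a finite set of closed points of $W\setminus\{x\}$ lying on none of the curves of $|f|$. We claim that some admissible $g\in fR^\times$ is a unit at $T$.

Enlarge $T$, keeping this property, so that it meets every component of $W$ and every curve of $W\cap Y$. In the semilocal ring of $\widetilde W$ over $T\cup\{x\}$, consider the preimage of the ideal $fR$. It is the unit ideal over $T$ and is principal over $x$. Hence it is principal, and a generator is the required $g$.

For admissible $g$, let $B(g)$ be the finite set of points of $(W\cap Y)\setminus\{x\}$ where $g$ is not a unit. Choose admissible $g_i\in f_iR^\times$ for all $i$. Take $g_1$ to be a unit on $\|f_2\|$, and then $g_2$ to be a unit on $B(g_1)$. Put
$$\Sigma=\{x\}\cup\Sigma_0\cup\bigcup_iB(g_i).$$
For each $z\in\Sigma\setminus\{x\}$, pick $i(z)\in\{1,2\}$ such that $g_{i(z)}$ is a unit at $z$.

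Choose successively admissible functions $w_1,\dots,w_m$ such that:

- $w_i$ is a unit on $\Sigma$ and on $B(w_j)$ for $j<i$;
- at $x$, $w_i$ is close to $f_i/g_i$;
- at $z\in\Sigma\setminus\{x\}$, $w_i$ is close to $g_i^{-1}$ if $i=i(z)$, and close to $1$ otherwise.

Let $\xi=\{w_1g_1,\dots,w_mg_m\}$. By (iii), $\sigma_x\xi=\langle f_1,f_2\rangle$. For $z\in\Sigma\setminus\{x\}$, apply (iii) to the tuple $(g_i)$ with its $i(z)$-th entry replaced by $1$. This gives $\sigma_z\xi=0$. The precision required in both cases is fixed before the $w_i$ are chosen.

At a point of $(W\cap Y)\setminus\Sigma$, at most one entry of $\xi$ is a non-unit, so (ii) applies. Now (i) gives $\sigma_x\xi=0$.

**Step 2: $\langle f,g\rangle=0$ if $f,g\in G$ and $|f|\cap|g|=\emptyset$.**

Write $f=a/b$ with $a,b\in M$ outside the primes of $|g|$. Then write $g$ as a quotient of elements of $M$ outside the primes of $|a|\cup|b|$. This reduces us to $f,g\in M$.

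The ideal $J=(f,g)$ then contains a power of $\mathfrak r$. By the Chinese remainder theorem there is an admissible $h\in R$ which is a unit on $\|f\|\cup\|g\|$ and satisfies $h\equiv f+g\pmod{\mathfrak rJ}$. Thus $h=uf+vg$ with $u,v\in1+\mathfrak r$, and $\|h\|$ is disjoint from $\|f\|\cup\|g\|$.

By Step 1, the pairing vanishes when one argument is a unit of $R$. Hence, by (6) and Step 1,
$$\langle f,g\rangle=\langle uf,vg\rangle=\langle-uf,h\rangle-\langle vg,h\rangle=0.$$

**Step 3: the general case.**

Let $Q=|f|\cap|g|$. For $c\in Q$, use prime avoidance to choose a uniformizer $\pi_c\in M$ at $c$ lying in no other prime of $|f|\cup|g|$. Then choose uniformizers $\pi_c'\in M$ at $c$ lying in no other prime of $|f|\cup|g|\cup\bigcup_{b\in Q}|\pi_b|$.

We may also assume $\pi_c+\pi'_c\in M$. Indeed, $\pi'_c\mathfrak r$ lies in no prime of $\mathcal P$. By prime avoidance for cosets, we can achieve this by multiplying $\pi'_c$ by an element of $1+\mathfrak r$.

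Write
$$f=f_0\prod_{c\in Q}\pi_c^{a_c},\qquad g=g_0\prod_{c\in Q}(\pi'_c)^{b_c},$$
with $f_0,g_0$ units at all primes of $Q$. On expanding $\langle f,g\rangle$, Step 2 kills every term except the multiples of $\langle\pi_c,\pi'_c\rangle$. By (6),
$$\langle\pi_c,\pi_c'\rangle=\langle-\pi_c/\pi'_c,\ \pi_c+\pi'_c\rangle.$$
At a prime of $|\pi_c/\pi_c'|$ exactly one of $\pi_c,\pi'_c$ vanishes, so their sum does not. Step 2 applies again. ∎

## 6. Push-forward and henselian reciprocity

Let $e\ge2$ and let $x\in Y$ be closed. Define
$$\delta_x:Z_{n+1}(U\times_XX_x^\circ)\to A.$$
In the Zariski case it is $\lambda_x$. In the Nisnevich case, on the summand belonging to a valuation $v$, it is the continuous extension of $\lambda_v$ to the henselization (Lemma 3.1). In both cases, $\lambda_x$ is restriction to $X_x^\circ$ followed by $\delta_x$.

**Proposition 6.1.** *The map $\delta_x$ factors through $A_{n+1}(X_x^\circ)$.*

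In the Zariski case this is Proposition 5.1, together with (G3) for $X_x^\circ$. Indeed, a unit of $\Lambda_C$ on a curve $C\subset X_x^\circ$ is a quotient of two elements of the kind considered there. The Nisnevich case needs the following result, whose proof uses only the Zariski case.

**Proposition 6.2.** *For $e\geq 1$, push-forward along $p:\mathbb P^1_X\to X$ induces $p_*:A_n(\mathbb P^1_X)\to A_n(X,Y)$.*

*Proof.* We induct on $e$. Let $C\subset\mathbb P^1_X$ be a parameter curve and let $u_i\in\Lambda_C^\times$. Components contracted by $p$ lie over closed points of $U$. They contribute zero, by Weil reciprocity. So $p_*\partial\{u\}_C=\partial^U\beta$, where $\beta$ is obtained from the other components by norms. By (4), it suffices to show $\lambda_x\beta=0$ for each closed $x\in Y$.

Put $O=\mathcal O_{X,x}$. The base change $C_O$ is finite over $O$. Let $T$ be its set of closed points; we may assume $T\neq\emptyset$. As in Lemma 2.2, choose a binary form $h_1$ over $O$ which vanishes on $C_O$, is nonzero on the closed fibre of $\mathbb P^1_O$, and is part of a minimal generating set of the ideal of $C_O$ at each point of $T$. Then $V(h_1)=\operatorname{Spec}B$ is finite and flat over $O$.

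Suppose $e=1$. Then $C_O=V(h_1)$ near $T$, so $C_O$ is finite and flat. We claim that $\beta$ is, near $x$, a sum of symbols of units of $O$. For $n=0$, use the determinant. For $n>0$ the residue field is infinite, so after a change of coordinate $C_O$ lies in $\mathbb A^1_O$. It is then defined by a monic polynomial, and Lemma 3.3(a) applies. Now (5) gives $\lambda_x\beta=0$.

Suppose $e\ge2$. The ideal of $C_O$ in the semilocal ring $B$ has generators $h_2,\dots,h_e$, with $h_2$ a unit at the closed points outside $T$. Put $W=\operatorname{Spec}B/(h_2,\dots,h_{e-1})$.

This scheme has pure dimension two and no component over $Y$. For $e=2$ this follows from flatness. For $e>2$, all its closed points lie in $T$, and it follows from Krull's theorem and $W\cap V(h_e)=C_O$.

Thus the restriction of $W$ over the Zariski punctured spectrum $X_x^\circ$ is a parameter curve in $\mathbb P^1_{X_x^\circ}$. On it, $h_e$ is a unit at the generic points and at the points over $Y$. Lift the $u_i$ to units $\tilde u_i$ of $B$. By (1),
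$$\partial_W\{h_e,\tilde u_0,\dots,\tilde u_n\}=\{u\}_{C_O}.$$
So $\{u\}_{C_O}\in R_{n+1}(\mathbb P^1_{X_x^\circ})$. By induction, $\beta$ restricts to an element of $R_{n+1}(X_x^\circ)$. The Zariski case of Proposition 6.1 gives $\lambda_x\beta=0$. ∎

*Proof of Proposition 6.1 in the Nisnevich case.* By (G3) it suffices to treat a relation given by $e-2$ equations and a symbol of elements of $\mathcal O_{X,x}^h$.

These data descend to a standard étale neighbourhood of $x$. Such a neighbourhood is a hypersurface germ in $\mathbb P^1_X$, at a point $x_1$ with $k(x_1)=k(x)$. We obtain a surface germ $W$ at $x_1$, cut out in $\mathbb P^1_X$ by $e-1$ equations, and a symbol $\xi$. The given relation is the pull-back of $\partial_W\xi$. By Proposition 5.1 for $\mathbb P^1_X$, we have $\lambda_{x_1}\partial_W\xi=0$.

It remains to apply $p_*$ and compare the local symbols. Let $F_1$ be the function field of a curve in this germ, not lying over $Y$, and let $F$ be that of its image in $X$. Let $w$ be a valuation of $F_1$ over $x_1$, and $v=w|_F$. By étaleness, $(F_1,w)$ and $(F,v)$ have the same henselization. We need $p_*\lambda_w=\lambda_v$ on its group $K_{n+1}$.

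By continuity it suffices to check this on $\{a_0,\dots,a_n\}$ with $a_i\in F^\times$. Choose $b\in F_1^\times$ close to $a_0$ at $w$ and close to $1$ at all other valuations over $Y$. Then $Nb=N_{F_1/F}b$ is close to $a_0$ at $v$ and close to $1$ at the other valuations over $Y$. The projection formula gives
$$p_*\lambda_w\{a_0,\dots,a_n\}=-p_*\partial\{b,a_1,\dots,a_n\}=-\partial^U\{Nb,a_1,\dots,a_n\}=\lambda_v\{a_0,\dots,a_n\}.\qquad∎$$

## 7. Proofs of Theorem 2.1 and Theorem A

*Proof of Theorem 2.1.* We induct on $e$. By Proposition 4.3 we may assume $e\ge2$.

For a closed point $x\in Y$, the pair $X_x^\circ$ satisfies (H) for every $n$. By induction and (3), $H^e_x\cong A_{n+1}(X_x^\circ)$. So Proposition 6.1 gives a map $H^e_x\to A_n(X,Y)$. Together with the quotient map on $E^e_U=Z_n(U)$, these define
$$\psi:E^e\to A_n(X,Y).$$
For $\beta\in E^{e-1}_U$, we have $\psi(\mathsf d\beta)=\sum_x\lambda_x\beta=0$ by (4). Lemma 4.2 with $q=e-1$ gives $\mathsf dE^{e-1}=\mathsf dE^{e-1}_U$.

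By (2), $\psi$ therefore descends to $H^e(X,\mathcal K_{n+e})$. It satisfies $\psi\rho=\mathrm{id}$, and $\rho$ is surjective. ∎

*Proof of Theorem A.* The group $CH_0^{LW}(X,Y)$ is defined like $A_0(X,Y)$, but using only *Cartier curves*. These are the parameter curves defined by a regular sequence at their points in $Y$ ([LW, Definition 1.2], [L2, §1]). We must show that Cartier curves generate $R_0(X,Y)$. The argument is a moving lemma of the type in [BS, Lemma 2.1].

The non-Cohen–Macaulay locus $N\subset Y$ has dimension at most $d-2$, since $X$ is reduced. A parameter curve missing $N$ is Cartier.

Say that a curve $C=V(s_1,\dots,s_{d-1})$ in general position has *level $j$* if some $j$ of its equations cut out a subset $N'\subset N$ of dimension at most $d-2-j$. Every such curve has level $0$, and a curve of level $d-1$ misses $N$. By (G3) it suffices to express a relation $\operatorname{div}_C f$ of level $j<d-1$ through relations of level $j+1$.

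Renumber so that $s_1$ is not one of the $j$ equations. Write $f=a/b$ with forms of equal degree, such that $(s,a)$ and $(s,b)$ are in general position and $a,b$ vanish at no generic point of $N'$. This requires nonvanishing at finitely many points. Those lying on $C$ are generic points of $C$ or lie in $Y$. So $f$ lifts to a unit of the semilocal ring of $X$ at all these points, and the choice is possible.

Next choose forms $t,t'$ with $\deg t'=\deg t+\deg s_1$. We require that they vanish at no generic point of $N'$, and that adding either of them to $(s,a)$ or $(s,b)$ preserves general position. Put $C_h=V(s_2,\dots,s_{d-1},h)$. By (1),
$$\operatorname{div}_C\frac ab=\operatorname{div}_{C_a}\frac{s_1t}{t'}-\operatorname{div}_{C_b}\frac{s_1t}{t'}-\operatorname{div}_{C_t}\frac ab+\operatorname{div}_{C_{t'}}\frac ab.$$
The four curves on the right have level $j+1$. Hence $CH^{LW}_0(X,Y)=A_0(X,Y)$, and Theorem 2.1 applies. ∎

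**Construction 7.1.** Let $X$ be quasi-projective over $k$, and let $\nu:C\to X$ be a finite map from a reduced curve with $\nu^{-1}Y$ finite. Choose an affine open $V\subset X$ containing $\nu(C)\cap Y$ and the generic points of $\nu(C)$. Embed $\nu^{-1}V$ in $V\times\mathbb A^r$, and take its closure $C'$ in $X_r=X\times(\mathbb P^1)^r$.

Then $C'$ is birational to $C$ and is isomorphic to it near the points over $Y$. The divisors of a rational function on $C$ and on $C'$ have the same push-forward to $X$. By Proposition 6.2, push-forward carries $R_0(X_r)$ into $R_0(X,Y)$.

**Corollary 7.2.** *In Theorem A, the group $CH_0^{LW}(X,Y)$ is independent of $Y$. Its canonical surjection onto the lci Chow group* [GKR, §2.1] *is an isomorphism.*

*Proof.* The first claim is immediate. The relations of the lci group are the cycles $\nu_*\operatorname{div}f$, where $\nu$ is as in Construction 7.1 and is an lci morphism over $Y$, and $f$ is a unit over $Y$. In that case $C'$ is a parameter curve in $X_r$. So these cycles lie in $R_0(X,Y)$. ∎

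## 8. Cycles with modulus

For a closed subscheme $D\subset X$, the group $CH_0(X|D)$ is the quotient of $Z_0(X\setminus D)$ by the cycles $\nu_*\operatorname{div}f$. Here $\nu:C\to X$ is a finite map from an integral normal curve, $\nu(C)\not\subset D$, and $f\in1+\mathcal I_D\mathcal O_{C,z}$ at every point $z$ over $D$. This group is covariant for proper maps when the source has the pulled-back modulus.

Let $(X,Y)$ be a pair of dimension $d$, quasi-projective over $k$, and let $D$ be supported in $Y$. We do not yet assume that $X$ is regular. Put
$$T_m(X,D)=H^d(X,\mathcal K^M_{m,(X,D)}).$$

Let $S=\operatorname{Spec}_X(\mathcal O_X\times_{\mathcal O_D}\mathcal O_X)$ be the double of $X$ along $D$. It has a finite projection $\nabla:S\to X$ with two sections $\iota_\pm$. Together with $\nabla^{-1}Y$ it is a pair, whose open part is $U_+\sqcup U_-$. We embed $S$ by a power of the pull-back of an ample line bundle on $X$.

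**Lemma 8.1.** *For $m\ge d$, the group $T_m(X,D)$ is the kernel of $\iota_-^*$ on $H^d(S,\mathcal K^M_m)$, with the class of $x\in U$ corresponding to that of $x_+$. The cycle map $Z_{m-d}(U)\to T_m(X,D)$ is surjective.*

*Proof.* Let $\mathcal N=\ker(\mathcal K^M_{m,S}\to\iota_{-*}\mathcal K^M_{m,X})$. Since $\nabla^*$ splits $\iota_-^*$ in every degree, the kernel in question is $H^d(S,\mathcal N)$.

The map $\mathcal N\to\iota_{+*}\mathcal K^M_{m,(X,D)}$ is an isomorphism off $D$. It is also surjective. Indeed, its target is locally generated by symbols with an entry $1+a$, $a\in\mathcal I_D$ [KaS, Lemma 1.3.1]. Lift that entry to $(1+a,1)$ and the others diagonally. Since $\dim D<d$, the map is an isomorphism on $H^d$.

Finally, the projector $1-\nabla^*\iota_-^*$ fixes a cycle $z_+$ on $U_+$ and sends $z_-$ to $-z_+$. Apply Proposition 4.3 to $S$. ∎

**Lemma 8.2.** *There is a homomorphism $\varepsilon:T_d(X,D)\to CH_0(X|D)$ sending the class of each $x\in U_{(0)}$ to $[x]$.*

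*Proof.* By Lemma 8.1 and Theorem 2.1, it suffices to show that $x_\pm\mapsto\pm[x]$ kills $R_0(S)$.

By (G3) and (1), $R_0(S)$ is generated by differences of cycles $[V(s_1,\dots,s_d)]$, where $V(s)$ is finite and lies in $U_+\sqcup U_-$. Each $s_i$ is a pair $(s_i^+,s_i^-)$ of sections of one line bundle on $X$ that agree on $D$. We show that $[V(s^+)]=[V(s^-)]$ in $CH_0(X|D)$.

Let $\Gamma\subset X\times\mathbb A^1$ be the zero scheme of the sections $s_i^++t(s_i^--s_i^+)$. It misses $D\times\mathbb A^1$. Intersecting $[X\times\mathbb A^1]$ with these $d$ pseudo-divisors gives a class in $CH_1(\Gamma)$. Let $\gamma$ be a cycle representing it.

By commutativity of intersection with pseudo-divisors [F, §2.4], the fibres of $\gamma$ at $t=0$ and $t=1$ are $[V(s^+)]$ and $[V(s^-)]$. These are equalities of cycles, because the two fibres of $\Gamma$ are finite.

Let $C$ be the normalization of the closure in $X\times\mathbb P^1$ of a component of $\gamma$. At a point of $C$ over $D$, some $s_i^+$ is invertible. The equation $s_i^+=t(s_i^+-s_i^-)$ then gives $t^{-1}\in\mathcal I_D\mathcal O_C$ there. So the push-forward of $\operatorname{div}_C(1-t^{-1})$ is a relation with modulus, or is zero if $C$ is contracted in $X$. Summing over $\gamma$ gives $[V(s^-)]-[V(s^+)]$. ∎

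*Proof of Theorem B.* Take $Y=|D|$. By Lemmas 8.1 and 8.2, it remains to show that $Z_0(U)\to T_d(X,D)$ kills each relation $\nu_*\operatorname{div}f$ with modulus.

Form $C'\subset X_r$ as in Construction 7.1. Both $C'$ and $X_r$ are regular at the points over $D$, so $C'$ is a parameter curve. Hence so is $C'\times_XS\subset S\times(\mathbb P^1)^r$, which consists of two copies of $C'$ away from $D$.

The function $(f,1)$ on this curve is a unit over $D$. Indeed, if $f=1+\sum a_ig_i$ with $a_i\in\mathcal I_D$, then $(f,1)=1+\sum(a_i,0)g_i$. Proposition 6.2 gives $(\nu_*\operatorname{div}f)_+\in R_0(S)$. So its class in $T_d(X,D)\subset H^d(S,\mathcal K^M_d)$ vanishes. ∎

The next section needs a uniform version of this argument for singular $X$.

**Lemma 8.3.** *In the situation of Theorem A, there is a closed subscheme $D$ with support $Y$ such that the identity of $Z_0(U)$ induces $CH_0(X|D)\to A_0(X,Y)$.*

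*Proof.* Embed $X$ as a closed subscheme of codimension $q$ in an open subset $M$ of projective space, with ideal $\mathcal I$. The sheaf $\Omega_M$ of differentials over the prime field is locally free, possibly of infinite rank. Let $\mathcal J\subset\mathcal O_X$ be the ideal of $q\times q$ minors of $\mathcal I/\mathcal I^2\to\Omega_M|_X$.

The ideal $\mathcal J$ is trivial on $U$, because $\mathfrak m_x/\mathfrak m_x^2\to\Omega_M\otimes k(x)$ is injective at every $x\in M$. Define $D$ by $\mathcal J\mathcal I_Y$.

Consider a relation with modulus $D$, given by $(C,f)$. The formation of $\mathcal J$ commutes with passing to $X_r$. By Construction 7.1 we may therefore assume that $C\subset X$ and that $C$ is regular along $C\cap Y$. We may also assume that $C\cap Y\ne\emptyset$.

At $z\in C\cap Y$, let $\mathfrak p$ and $\mathfrak P$ be the ideals of $C$ in $X$ and in $M$. Let $O=\mathcal O_{C,z}$, a discrete valuation ring. There is an exact sequence
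$$\mathcal I\otimes O\to\mathfrak P/\mathfrak P^2\to\mathfrak p/\mathfrak p^2\to0.$$
The middle term is free of rank $d+q-1$, and the last has rank $d-1$. The map $\mathcal I\otimes O\to\Omega_M\otimes O$ factors through $\mathfrak P/\mathfrak P^2$. Hence, if $L_z$ is the torsion submodule of $\mathfrak p/\mathfrak p^2$,
$$\mathcal JO\subset\operatorname{Fitt}_{d-1}(\mathfrak p/\mathfrak p^2)=\operatorname{Fitt}_0(L_z).$$

By Lemma 2.2, choose a parameter curve $C_1=V(s_1,\dots,s_{d-1})\supset C$ such that the $s_i$ give a basis of $(\mathfrak p/\mathfrak p^2)/L_z$ at every such $z$. The ideal $\bar{\mathfrak p}$ of $C$ in $\mathcal O_{C_1,z}$ satisfies $\bar{\mathfrak p}\otimes O\cong L_z$. In particular, $C$ has multiplicity one in $C_1$.

The ideal $\operatorname{Fitt}_0(\bar{\mathfrak p})$ annihilates $\bar{\mathfrak p}$, so it vanishes at the generic points of the other components. Its image in $O$ contains $\mathcal JO$. Thus $f$, extended by $1$ on the other components, is a unit of $(C_1)_{\rm red}$ at every point of $Y$. It lifts to a unit of $\Lambda_{C_1}$, so $\operatorname{div}f\in R_0(X,Y)$. ∎

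## 9. Motivic cohomology

In this section cohomology is Nisnevich and $m\ge1$. Let $\mathbb Z(m)$ be the complex of [EM]. Write $H^{i,m}(X)$ for its cohomology, and $H^{i,m}(X,D)$ for that of the fibre of $\mathbb Z(m)(X)\to\mathbb Z(m)(D)$. We use the following facts.

- **(M1)** $\mathbb Z(m)$ is a finitary Nisnevich sheaf [EM, Theorem 1.1].
- **(M2)** $\mathcal H^m(\mathbb Z(m))=\mathcal K_m$ [EM, Theorem 1.9].
- **(M3)** For noetherian $X$, $H^{i,m}(X)=0$ if $i>m+\dim X$ [EM, Theorem 1.14].
- **(M4)** Let $X'\to X$ be a proper map of noetherian schemes that is an isomorphism off $Y$. Let $rY$ denote the infinitesimal thickenings of $Y$, and $rY'$ their pull-backs. Then $\{H^{i,m}(X,rY)\}_r\to\{H^{i,m}(X',rY')\}_r$ is a pro-isomorphism [EM, Theorem 1.15].
- **(M5)** For a henselian valuation ring $V$, $H^{i,m}(V)=0$ if $i>m$.
- **(M6)** For a local ring $O$, $H^{i,m}(O)=H^{i,m}(O_{\rm red})$ if $i>m$.

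Fact (M5) holds because $\mathbb Z(m)$ has the same cdh sheafification as lisse motivic cohomology, which is locally in degrees $\le m$ [EM, §1.1, Theorems 1.4 and 1.10].

For (M6), by (M1) it suffices to show that the relative term for a nilpotent ideal $I$ lies in degrees $\le m$. We use [EM, Theorem 1.6]. In characteristic zero this term is $\operatorname{fib}(L\Omega^{<m}_O\to L\Omega^{<m}_{O/I})[-1]$, and the bound follows from the surjectivity of $\Omega^{m-1}_O\to\Omega^{m-1}_{O/I}$. In characteristic $p$ it is relative syntomic cohomology, and the bound is [AMMN, Theorem 5.2].

### The comparison maps

If $\dim X\le e$, truncation gives
$$\theta:H^e(X,\mathcal K^M_m)\twoheadrightarrow H^e(X,\mathcal K_m)=H^{e+m}(X,\tau^{\le m}\mathbb Z(m))\to H^{e+m,m}(X).$$

Suppose also that $e\geq 1$ and $\dim D<e$. The fibre $\mathcal F$ of $\tau^{\le m}\mathbb Z(m)_X\to\tau^{\le m}\mathbb Z(m)_D$ lies in degrees $\le m$. Its sheaf $\mathcal H^m$ surjects onto $\ker(\mathcal K_{m,X}\to\mathcal K_{m,D})$, with kernel supported on $D$. The latter sheaf differs from $\mathcal K^M_{m,(X,D)}$ only at closed points, and not at all if $m=1$. We obtain
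$$\theta:H^e(X,\mathcal K^M_{m,(X,D)})\twoheadrightarrow H^{e+m}(X,\mathcal F)\to H^{e+m,m}(X,D),$$
where the first arrow is bijective if $m=e$. The maps $\theta$ are compatible with pull-backs and with the boundary maps of the pair.

**Lemma 9.1.** *Let $X$ be reduced and quasi-projective over $k$, of pure dimension $e\ge1$, and let $D$ be nowhere dense. Let $X'$ run over the reduced projective birational modifications of $X$, and put $D'=D\times_XX'$. In the colimit over $X'$, the maps $\theta$ for $X'$ and for $(X',D')$ are surjective. They are bijective if $m=e$.*

*Proof.* It suffices to show that
$$\operatorname{colim}_{X'}H^j\big(Z\times_XX',\mathcal H^i(\mathbb Z(m))\big)=0$$
for all $j$, all $i>m$, and $Z=X$ or $Z=D$.

Consider the finitary presheaf $V\mapsto H^{i,m}(V\times_XZ)$ on $X$-schemes. The reduction of a nonzero quotient of a henselian valuation ring is again a henselian valuation ring. By (M5) and (M6), the presheaf vanishes on henselian valuation rings. These form a conservative family of points for the cdh topology [GaK], so its cdh sheafification is zero. Let $\mathcal G$ be its Nisnevich sheafification. The groups above are $H^j(X',\mathcal G)$.

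Let $V\to X'$ be étale, separated and of finite type, and let $s\in\mathcal G(V)$. Every cdh cover is refined by a Nisnevich cover of a proper cdh cover [SV, Proposition 5.9]. So $s$ dies on a proper cdh cover of $V$. Taking the closure of generic sections, we see that it dies on a proper birational $V'\to V$.

By Raynaud–Gruson flattening [RG], there is a modification $X''\to X'$ over which the strict transform of $V'$ is flat. This strict transform is then proper, flat and birational over $V\times_{X'}X''$, hence isomorphic to it. So $s$ dies on $V\times_{X'}X''$.

Every cohomology class is represented by such a section on a term of a hypercover. Hence every class dies in the colimit. ∎

**Lemma 9.2.** *For any quasi-projective $k$-scheme $X$ with $\dim X\le e\le m$, the map $\theta:H^e(X,\mathcal K^M_m)\to H^{e+m,m}(X)$ is surjective.*

*Proof.* The cokernel is $H^{e+m}(X,\tau^{>m}\mathbb Z(m))$. By (M6) we may assume that $X$ is reduced. We induct on $e$. The case $e=0$ is (M2), and the case $\dim X<e$ is (M3).

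Let $\alpha\in H^{e+m,m}(X)$. By Lemma 9.1, there is a modification $X'$ of the union of the $e$-dimensional components on which $\alpha$ lies in the image of $\theta$. Choose a closed $Y$ of dimension less than $e$ such that $U=X\setminus Y$ is regular and $X'\to X$ is an isomorphism over $U$.

By Proposition 4.3, $\alpha|_{X'}$ is the class of an element of $Z_{m-e}(U)$. Subtracting the class of this element on $X$, we may assume $\alpha|_{X'}=0$.

By (M3), $\alpha$ lifts to $\alpha_r\in H^{e+m,m}(X,rY)$ for each $r$. The image of $\alpha_r$ in $H^{e+m,m}(X',rY')$ is a boundary from $H^{e-1+m,m}(rY')$. By induction it lies in the image of $\theta$. By Lemma 8.1 it is the class of some $z_r\in Z_{m-e}(U)$.

Thus $\alpha_r-[z_r]$ dies on $(X',rY')$. By (M4), for $r\gg0$ it dies in $H^{e+m,m}(X,Y)$. Hence $\alpha=[z_r]$, which lies in the image of $\theta$. ∎

*Proof of Theorem C.* Let $X$ be as in Theorem A and let $D$ be nowhere dense. For each modification $X'$, Lemma 8.2 and push-forward give
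$$T_d(X',D')\to CH_0(X'|D')\to CH_0(X|D).$$
These maps are compatible with pull-back between modifications. Indeed, by Lemma 8.1 the source is generated by the points of any sufficiently small dense open set. By Lemma 9.1 we obtain
$$\phi:H^{2d,d}(X,D)\to\operatorname{colim}H^{2d,d}(X',D')\cong\operatorname{colim}T_d(X',D')\to CH_0(X|D),$$
and $\phi\theta=\varepsilon$.

Consider the commutative diagram with exact rows
$$\begin{array}{ccccccc}
H^{d-1}(D,\mathcal K^M_d)&\xrightarrow{\ \partial\ }&T_d(X,D)&\xrightarrow{\ j\ }&H^d(X,\mathcal K^M_d)&\to&0\\
\downarrow\theta&&\downarrow\theta&&\downarrow\theta\\
H^{2d-1,d}(D)&\longrightarrow&H^{2d,d}(X,D)&\longrightarrow&H^{2d,d}(X)&\to&0.
\end{array}$$
The outer vertical maps are surjective by Lemma 9.2. Hence so is the middle one.

If $X$ is regular, $\varepsilon$ is bijective by Theorem B. The middle map is then injective, which proves the relative statement.

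For the absolute statement, choose $D$ as in Lemma 8.3. Then $j$ factors through $\varepsilon$, as one checks on points of $U$. Suppose $\theta(j\alpha)=0$ for some $\alpha\in T_d(X,D)$. By the diagram, $\theta(\alpha-\partial\beta)=0$ for some $\beta$. Applying $\phi$ gives $\varepsilon(\alpha-\partial\beta)=0$. Hence $j\alpha=j(\alpha-\partial\beta)=0$.

So the right vertical map is bijective, and Theorem A completes the proof. ∎
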